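\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Nilpotent group isomorphism in logspace\\ and in the counting hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
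\maketitle

\begin{abstract}
We prove that isomorphism of finitely generated nilpotent groups is decidable in logarithmic space when the nilpotency class and the rank are bounded. With no bound on either, and with the groups given by consistent weighted nilpotent presentations in binary, the problem lies in the counting hierarchy, and hence in polynomial space. Torsion is allowed throughout. Corresponding bounds hold for equivalence of integer tensors under $\GL_n(\Z)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Grunewald and Segal proved in 1980 that isomorphism of finitely generated nilpotent groups is decidable \cite{GS80}. Their proof gives no bound on the running time. For bounded class and rank, the other standard problems have since been placed in logspace and in $\mathrm{TC}^0$: normal forms, conjugacy and membership in \cite{MMNV15,MW17}, and subgroup conjugacy, normalizers, isolators and coset intersection in \cite{MMO17}. Isomorphism was left open. Macdonald, Miasnikov and Ovchinnikov asked whether it can be decided in polynomial time, or at least in exponential time \cite[Problem 1]{MMO17}.

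We prove the following.
\begin{itemize}
\item For arbitrary finite presentations of bounded class and rank, which is the setting of \cite{MMO17}, isomorphism is decidable in logarithmic space, and so in polynomial time (Theorem \ref{Thm:Logspace}).
\item For consistent weighted nilpotent presentations of any class and rank, with binary exponents, isomorphism lies in the counting hierarchy $\CH$. In particular it is decidable in polynomial space and exponential time. The same holds for arbitrary finite presentations of bounded class and any rank (Theorem \ref{Thm:CH}).
\item The orbit problem for $\GL_n(\Z)$ on integer tensors, with a congruence condition, lies in $\CH$ when $n$ is part of the input, and in linear space when $n$ is fixed (Theorem \ref{Thm:Orbit}).
\end{itemize}

The main obstacle is that every isomorphism may have exponentially many digits. We show that some isomorphism nevertheless has a description of polynomial length: each coordinate is the remainder of one short straight-line program modulo another. To find it we adjust a given isomorphism by automorphisms until it becomes a nonsingular zero of a short system of equations, and then apply Hensel's lemma. The semisimple part of the automorphism group is controlled by a spectral gap, the toral part by compact representations of algebraic numbers, and the unipotent part by a Mal'cev basis.

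Spectral gaps were used by Li and Margulis to bound equivalences of integral quadratic forms \cite{LM16}, and by Mohammadi, Salehi Golsefidy and Thilmany to bound diameters of arithmetic homogeneous spaces \cite{MST18}. We follow the same idea. The exponents in \cite{MST18} depend on the dimension in an unspecified way, whereas we need polynomial dependence, and we prove it in \S\ref{Sec:Diameter}. Bounding a volume by counting integer vectors in an orbit is in the spirit of Borel and Harish-Chandra \cite{BH62}, and the passage from groups to orbits follows \cite{GS80,Seg83}.

The closest recent work is that of Grochow, Qiao, Stange and Sun \cite{GQSS26}. They prove that many orbit problems over $\Z$ are equivalent to tensor isomorphism, note that the complexity of the Grunewald--Segal algorithm has not been analyzed, and put the $2\times2\times2$ case in quantum polynomial time. The existential theory of the reals has recently been placed in $\CH$ \cite{Ope26}. That result covers equivalence over $\R$, but not over $\Z$, and we do not use it.

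We do not obtain polynomial time for unbounded rank. That would put graph isomorphism in $\mathrm P$, already through finite $p$-groups of class two \cite{GQ23}. Nor do we treat arbitrary presentations of unbounded class. Our certificates have polynomial length, but we do not know how to check them in polynomial time.

\begin{problem}
Is isomorphism of finitely generated nilpotent groups of class two and unbounded rank in $\mathrm{NP}$?
\end{problem}

\section{Background}

We fix the input conventions for groups (\S\ref{Sec:Pres}) and tensors (\S\ref{Sec:Tensors}), describe our encoding of long integers (\S\ref{Sec:CH}), and list the results used as black boxes (\S\ref{Sec:Tools}).

\subsection{Nilpotent presentations}\label{Sec:Pres}

A \emph{weighted nilpotent presentation} (cf.\ \cite{Sim94}) has generators $a_1,\dots,a_m$, integer weights $1\le\omega_1\le\dots\le\omega_m\le c$, relative orders $e_i\in\{1,2,\dots,\infty\}$, and relations
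\begin{align}
a_j^{\epsilon}a_i^{\delta}&=a_i^{\delta}a_j^{\epsilon}\,u_{ij}^{\epsilon\delta}
 &&(i<j;\ \epsilon,\delta=\pm1),\label{rel1}\\
a_i^{e_i}&=u_i &&(e_i<\infty).\label{rel2}
\end{align}
Each word $u$ has the form $a_1^{t_1}\cdots a_m^{t_m}$. In (\ref{rel1}) it involves only generators of weight at least $\omega_i+\omega_j$, and in (\ref{rel2}) only generators of index greater than $i$. Exponents are written in binary and weights in unary.

The subgroups $G_i=\langle a_i,\dots,a_m\rangle$ form a central series of the presented group $G$. If $G_{(k)}$ is generated by the generators of weight at least $k$, then $[G_{(k)},G_{(l)}]\le G_{(k+l)}$, so $G$ has class at most $c$. We always assume that the presentation is \emph{consistent}, meaning that $|G_i:G_{i+1}|=e_i$. Every element then has a unique normal form $a_1^{t_1}\cdots a_m^{t_m}$ with $0\le t_i<e_i$ whenever $e_i<\infty$. We call the $t_i$ its \emph{coordinates}. The order of the torsion subgroup $T$ divides
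\[
E=\prod_{e_i<\infty}e_i .
\]

\begin{lemma}\label{Lem:Convert}
Fix $c$. A finite presentation $\langle X\mid R\rangle$, of length $L$, of a nilpotent group of class at most $c$ can be converted in polynomial time to a consistent weighted nilpotent presentation. If $|X|$ is also bounded, the conversion takes space $O(\log L)$, the number $m$ is bounded, and all exponents have $O(\log L)$ bits.
\end{lemma}

\begin{proof}
\emph{Algorithm.} Let $F$ be the free nilpotent group of class $c$ on $X$. Take its basic commutators as generators, with the relations (\ref{rel1}) that hold in $F$. The normal closure $K$ of $R$ is generated by the commutators $[r,x_1,\dots,x_k]$ with $r\in R$, $x_i\in X$ and $0\le k<c$. A generating sequence of $K$ in echelon form gives the relations (\ref{rel2}). Its pivots are the finite $e_i$.

\emph{Complexity.} For bounded $|X|$ this is the full-form sequence algorithm of \cite{MMNV15}. In general, compute in $F$ by the truncated Magnus embedding and treat one weight at a time. Given generators of $K\cap\gamma_k(F)$, put their coordinates of weight $k$ in Hermite normal form, with a transformation matrix \cite{KB79}. This gives the pivot elements of weight $k$. Then $K\cap\gamma_{k+1}(F)$ is the normal closure of the generators reduced by these pivots and of the commutators of the pivots with $X$. There are $c$ rounds, each taking polynomial time.
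\end{proof}

\subsection{Tensors}\label{Sec:Tensors}

Fix a finite list of pairs $(p_i,q_i)$, called the \emph{format}. A \emph{tensor} is an element of
\[
\bigoplus_i\,(\Z^n)^{\otimes p_i}\otimes(\Z^{n*})^{\otimes q_i},
\]
on which $\GL_n(\Z)$ acts in the usual way. We assume $n\ge2$, since our statements about tensors are trivial otherwise. Write $\Gamma(M)$ for the kernel of $\GL_n(\Z)\to\GL_n(\Z/M)$, and $\|\cdot\|$ for the Euclidean norm of a vector, matrix or tensor.

\subsection{Logspace, the counting hierarchy, and compressed integers}\label{Sec:CH}

\paragraph{Complexity classes.}
The counting hierarchy is $\CH=\mathrm{PP}\cup\mathrm{PP}^{\mathrm{PP}}\cup\cdots$. It is contained in $\mathrm{PSPACE}$, and a problem in $\mathrm{NP}$ or $\mathrm{coNP}$ relative to an oracle in $\CH$ is again in $\CH$. Logspace functions are closed under composition. Multiplication, division and Chinese remaindering of integers are in uniform $\mathrm{TC}^0$, hence in logspace \cite{HAB02}.

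\paragraph{Compressed integers.}
A \emph{circuit} is a straight-line program with operations $+,-,\times$, whose inputs are variables and rational constants written in binary. Its \emph{size} is the length of its description. By carrying a numerator and a constant denominator for each gate, we may make all constants integers. This multiplies each output by a nonzero constant.

A \emph{compressed integer} is a pair of circuits with integer constants and no variables, with values $A$ and $Q>0$. It denotes the integer in $(-Q/2,Q/2]$ that is congruent to $A$ modulo $Q$.

\begin{lemma}\label{Lem:Residue}
Given a compressed integer $z$ and a binary integer $M\ge1$, one can compute $z\bmod M$ in polynomial time with an oracle in $\CH$. Deciding whether a circuit vanishes at a tuple of compressed integers is in $\CH$.
\end{lemma}

\begin{proof}
The signs and the individual bits of $A$ and $Q$ are computable in $\CH$ \cite{ABKM09}. Apply the uniform threshold circuits for division to these exponentially long strings. As in \cite{ABKM09}, each layer of gates costs a bounded number of levels of $\CH$, and the depth is constant. This proves the first claim. For the second, make the constants integers. The value of the circuit has at most exponentially many bits, so it is zero if and only if it is zero modulo every $M$ of a suitable polynomial length.
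\end{proof}

Let $F$ be a tuple of polynomials in $k$ variables, computed by a circuit of size $s$. Call $y\in\Z^k$ a \emph{regular zero of size $s$} if $F(y)=0$ and the Jacobian $F'(y)$ has rank $k$. If a circuit $f$ takes an integer value at $y$, then $(y,f(y))$ is again a regular zero, since we may add a variable $t$ and the equation $t=f(y)$.

\begin{lemma}\label{Lem:Hensel}
The coordinates of a regular zero of size $s$ can be written as compressed integers of size $s^{O(1)}$.
\end{lemma}

\begin{proof}
Make the constants integers, and keep $k$ equations for which $\det F'(y)\neq0$. With one extra variable for each gate, $y$ extends to an isolated real zero of a quadratic system of polynomial size. By the \textbf{Real bound} of \S\ref{Sec:Tools}, $y$ has at most $2^{s^{O(1)}}$ bits. The same is then true of $\det F'(y)$, so some prime $p$ with $s^{O(1)}$ bits does not divide it. Let $y_0$ and $R_0$ be the residues of $y$ and $F'(y)^{-1}$ modulo $p$. Define, over $\Z$,
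\[
y_{i+1}=y_i-R_iF(y_i),\qquad R_{i+1}=2R_i-R_iF'(y_{i+1})R_i .
\]
Taylor's formula and the identity $1-F'(y_{i+1})R_{i+1}=(1-F'(y_{i+1})R_i)^2$ show by induction that $y_i\equiv y$ and $R_i\equiv F'(y)^{-1}$ modulo $p^{2^i}$. For some $i=s^{O(1)}$ we have $p^{2^i}>2\|y\|$. Both $y_i$ and $p^{2^i}$ have circuits of size $s^{O(1)}$.
\end{proof}

\subsection{Fundamental tools}\label{Sec:Tools}

We cite the following results by their names in bold.

\begin{itemize}
\item \textbf{Lattice bases.} Linearly independent vectors $f_1,\dots,f_k$ of a lattice can be replaced by a basis of the lattice points in their span, with the same partial spans and with lengths at most $\sum\|f_i\|$. By Minkowski's second theorem, a lattice of rank $k$, covolume $V$ and minimum at least $\rho$ has a basis with lengths at most $k^{O(k)}V\rho^{1-k}$.

\item \textbf{Real bound} \cite[Ch.~13]{BPR06}. Let a subset of $\R^k$ be defined by $s$ equations of degree at most $D$, with integer coefficients of at most $\tau$ bits. Every connected component contains a point $x$ with $\log\|x\|\le(\tau+\log s)(2D)^{O(k)}$.

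\item \textbf{Nondivergence} \cite[Thm.~5.3]{KM98}. Let $\Lambda\subset\R^k$ be a lattice of minimum at least $\rho$, where $\rho\le1/2$. Let $u_t$ be a unipotent one-parameter group. For every $t_0>0$, the minimum of $u_t\Lambda$ is at least $\rho^{k^{O(1)}}$ for at least half of the $t\in[0,t_0]$. Indeed, the proof in \cite{KM98} bounds the proportion of times with minimum below $\epsilon$ by $2^{O(k)}(\epsilon/\rho')^{1/k^2}$, where $\rho'\le1/k$ bounds from below the covolumes of the subgroups of $\Lambda$. By Minkowski's theorem one may take $\rho'=(\rho/k)^{O(k)}$.

\item \textbf{Automorphic bound} \cite[Thm.~1.11 and \S3]{GMO08}, based on \cite{Clo03,Oh02}. There is an absolute constant $\epsilon_0>0$ with the following property. Let $\mathbf S$ be a simply connected almost $\Q$-simple group and $\Delta$ a congruence subgroup. Let $S_0$ be a noncompact simple factor of $\mathbf S(\R)$, with highest restricted root $\beta$. Let $f,f'\in L^2(\Delta\backslash\mathbf S(\R))$ have mean zero and be finite under a maximal compact subgroup. If $g\in S_0$ has Cartan projection $Y$, then $|\langle gf,f'\rangle|\le C(f,f')e^{-\epsilon_0\beta(Y)}$.

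\item \textbf{Connectivity} \cite{Rei08}. In logspace one can decide whether two vertices of an undirected graph are connected, and if so output a walk between them.

\item \textbf{Roots} (Mal'cev; see \cite[Ch.~6]{Seg83}). Let $G$ be nilpotent of class at most $c$, and write $G^N$ for the subgroup generated by the $N$th powers. If $N'=N^{c^2}$, then every element of $G^{N'}$ is an $N$th power.
\end{itemize}

The next lemma removes the unspecified constant from the automorphic bound.

\begin{lemma}\label{Lem:Gap}
Let $\mathbf S$ be a simply connected semisimple $\Q$-group of dimension $k$, let $\Delta$ be a congruence subgroup, and give the symmetric space $X$ of $\mathbf S(\R)$ the Killing metric. For the normalized volume on $\Delta\backslash X$, every bounded Lipschitz function $f$ satisfies
\[
\int|\nabla f|^2\ge\lambda\operatorname{Var}(f),\qquad\text{where }1/\lambda=O(k^2).
\]
\end{lemma}

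\begin{proof}
The inequality passes to products and descends from finite covers. So we may assume that $\mathbf S$ is almost $\Q$-simple, with a noncompact real factor $S_0$. Let $\varrho$ be the half-sum of the positive restricted roots of $S_0$, with multiplicities. On the positive chamber,
\[
\beta\le2\varrho\le k\beta\quad\text{and}\quad |Y|^2\le k\beta(Y)^2 .
\]
Thus $|\varrho|^2\ge1/(4k)$. The Haar density is $O(e^{2\varrho(Y)})$, so the coefficients in the \textbf{Automorphic bound} lie in $L^{2q}(S_0)$ for an integer $q=O(k)$.

Let $f$ be a smooth real function on $\Delta\backslash X$ of mean zero and norm one, constant outside a compact set. By \cite{CHH88}, $\langle gf,f\rangle\le\Xi(g)^{1/q}$ for $g\in S_0$, where $\Xi$ is the Harish-Chandra function. Both sides are functions on the symmetric space of $S_0$, with maximum $1$ at the base point. Since $\Xi$ has Laplace eigenvalue $|\varrho|^2$, comparing Laplacians there gives $\int|\nabla f|^2\ge|\varrho|^2/q$. The general case follows by approximation.
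\end{proof}

\section{Algorithmic problems}

We begin with a convention on sizes. In \S\S\ref{Sec:Stab}--\ref{Sec:Orbit} we are given tensors $v,w$ and a modulus $M$, and $B\ge2$ bounds $M$ and the absolute values of all entries of $v$ and $w$.
\begin{itemize}
\item A positive number is \emph{small} if it is at most $B^{n^{O(1)}}$.
\item A rational vector, matrix or tensor has \emph{small height} if its norm and a common denominator of its entries are small.
\item An invertible real matrix $g$ is \emph{bounded} if $\|g\|$ and $\|g^{-1}\|$ are small.
\end{itemize}
The implied constant in a conclusion depends only on the format and on the implied constants in the hypotheses. We chain only a bounded number of such implications. A product of $n^{O(1)}$ numbers that are small with the same constant is small. The number of integer matrices or tensors of small norm is small. By Cramer's rule and \textbf{Lattice bases}, if a subspace is spanned or cut out by vectors of small height, its integer points have a basis of small height.

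Small integers have polynomially many bits. For fixed $n$ they have $O(\log B)$ bits. Thus the same estimates serve for both of our complexity bounds.

\subsection{The stabilizer of a tensor}\label{Sec:Stab}

Let $H$ be the stabilizer of $v$ in $\GL_n(\R)$, and put
\[
\Gamma=H\cap\Gamma(M),\qquad \fh=\{Y\in M_n(\Q)\mid Yv=0\},
\]
where $Yv$ denotes the Lie algebra action. Let $\mathcal A$ be the unital associative algebra generated by $\fh$. It is spanned by the words of length less than $n^2$ in a basis of $\fh$. Its radical is $J=\{a\in\mathcal A\mid\tr(a\mathcal A)=0\}$. Hence $\fh$, $\mathcal A$, $J$ and the subspaces $J^i\Q^n$ all have bases of small height.

After applying a bounded element of $\GL_n(\Z)$ to $v$, we may assume that the $J^i\Q^n$ form a standard coordinate flag. Let $P$ be the group of block triangular matrices preserving it. Then $H\le P$. For a block triangular matrix $g$, write $\bar g$ for its block diagonal part.

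The algebra $\bar{\mathcal A}\cong\mathcal A/J$ is semisimple. So $\bar\fh$ acts completely reducibly, and
\[
\bar\fh=\fs\oplus\fz,
\]
where $\fs=[\bar\fh,\bar\fh]$ is semisimple and $\fz$ is the center of $\bar\fh$. The center $C$ of $\bar{\mathcal A}$ contains $\fz$. It is a product of number fields $K_j$, whose identity elements we denote by $\varepsilon_j$. The spaces $\fs$, $\fz$ and $C$ have bases of small height. Put $\fs_\Z=\fs\cap M_n(\Z)$.

\begin{lemma}\label{Lem:Center}
The fields $K_j$ have small discriminants. Suppose that $x\in C$ has small conjugates and that $Dx$ is integral over $\Z$ for a small integer $D\ge1$. Then $x$ has small height. In particular each $\varepsilon_j$ has small height.
\end{lemma}

\begin{proof}
Let $(c_i)$ be a basis of small height of the order $C\cap M_n(\Z)$. The conjugates of $c_i$ are its eigenvalues, so they are small. Thus $(\mathrm{Tr}_{C/\Q}(c_ic_l))$ is a nonsingular integer matrix of small norm. Its determinant is divisible by the discriminant of each $K_j$. The numbers $D\,\mathrm{Tr}_{C/\Q}(xc_i)$ are small integers, and Cramer's rule recovers $x$ from them.
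\end{proof}

If $h$ lies in the identity component $H^\circ$, then $\bar h$ is a product of exponentials of elements of $\bar\fh_\R$, so it is a unit of $\bar{\mathcal A}_\R$. Define
\[
H^1=\{h\in H^\circ\mid\det(\bar h|_{\varepsilon_j\R^n})=1\text{ for all }j\}.
\]

\begin{lemma}\label{Lem:Reduce}
Let $h\in H^1$. Suppose that $\|\bar hY\bar h^{-1}\|\ge\rho$ for all nonzero $Y\in\fs_\Z$, where $1/\rho$ is small. Then there is $g\in P\cap\GL_n(\Z)$ such that $hg^{-1}$ is bounded. Consequently $gv$ has small height.
\end{lemma}

\begin{proof}
Each $\varepsilon_j\Q^n$ is a multiple of one simple $\bar{\mathcal A}$-module, and the determinant of $\bar h$ on that module is positive. Hence $\bar h$ has determinant $1$ on the real span of every $\bar{\mathcal A}$-submodule of $\Q^n$.

The lattice $\bar h\fs_\Z\bar h^{-1}$ in $\fs_\R$ has the same covolume as $\fs_\Z$, which is small. By \textbf{Lattice bases} it has a basis of small norm. Add to it an integer basis of $\fz$ of small norm. The resulting matrices generate the algebra $\bar{\mathcal A}_\R$ and map the lattice $\Lambda=\bar h\Z^n$ into itself.

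Let $y=\bar hy_0$ be a nonzero vector of $\Lambda$, and put $W=\bar{\mathcal A}_\R y=\bar{\mathcal A}_\R y_0$. This is the real span of a submodule of $\Q^n$. Therefore $\Lambda\cap W=\bar h(\Z^n\cap W)$ has covolume at least $1$. On the other hand, $W$ is spanned by the images of $y$ under words of length less than $n$ in our generators. These images lie in $\Lambda$, and their lengths exceed $\|y\|$ by at most a small factor. So $1/\|y\|$ is small.

Each diagonal block of $\bar h$ thus defines a lattice of covolume $1$ whose minimum has small inverse. By \textbf{Lattice bases} there is a block diagonal $g_1\in\GL_n(\Z)$ with $\bar hg_1^{-1}$ bounded. Write $hg_1^{-1}=\bar hg_1^{-1}u$ with $u$ block unitriangular. Right multiplication by an integer block unitriangular matrix brings the off-diagonal entries of $u$ into $[0,1)$, which makes $u$ bounded. This gives $g$. Finally, $gv=(gh^{-1})v$ is an integer tensor of small norm.
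\end{proof}

\subsection{A diameter bound}\label{Sec:Diameter}

Let $\kappa$ be the Killing form of $\fs$, and let $k=\dim\fs\le n^2$. We regard the symmetric space $X$ of $\fs_\R$ as the set of Cartan involutions. Each $\theta\in X$ defines a norm by $|Y|_\theta^2=-\kappa(Y,\theta Y)$. Automorphisms $\alpha$ of $\fs_\R$ act isometrically on $X$, with $|\alpha Y|_{\alpha\theta}=|Y|_\theta$. Up to a factor $\sqrt k$, the distance $\dist(\theta,\theta')$ is the logarithm of the largest ratio between the two norms. The group $H$ acts on $X$ through $h\mapsto\Ad\bar h$, and $H^1$ acts transitively.

The proof of the next lemma combines the convexity argument of Kempf and Ness \cite{KN79} with the formula behind Whitehead's lemma.

\begin{lemma}\label{Lem:Cartan}
There is $\theta_v\in X$ such that $|\cdot|_{\theta_v}$ and $\|\cdot\|$ agree on $\fs_\R$ up to a small factor.
\end{lemma}

\begin{proof}
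Assume $k>0$. The norms $|\cdot|_\theta$ form a closed submanifold of the symmetric space of all inner products on $\fs_\R$. Choose $\theta$ nearest to $\|\cdot\|$, and write $\|Y\|=|e^AY|_\theta$ with $A$ self-adjoint for $|\cdot|_\theta$. By minimality, $A$ is orthogonal to the self-adjoint elements of $\ad\fs_\R$. It is automatically orthogonal to the skew ones, so $A\perp\ad\fs_\R$. We must show that its Hilbert--Schmidt norm $|A|$ is at most $n^{O(1)}\log B$.

Take a $\theta$-orthonormal basis $(y_i)$ with $Ay_i=\alpha_iy_i$, and write $[y_i,y_j]=\sum_lc_{ij}^ly_l$. The operator $\ad Y$ has Hilbert--Schmidt norm $|Y|_\theta$, and the form $\kappa([\cdot,\cdot],\cdot)$ is alternating. Hence the sum of $(c_{ij}^l)^2$ over any two of the three indices is $1$. Give the triple $(i,j,l)$ probability $(c_{ij}^l)^2/k$, and put $\xi=\alpha_l-\alpha_i-\alpha_j$. Then $\mathbb E\xi=-\tr A/k$.

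The basis $(e^{-\alpha_i}y_i)$ is orthonormal for $\|\cdot\|$. In this basis $\kappa$ has determinant $\pm e^{-2\tr A}$. This is a nonzero small integer divided by the squared covolume of $\fs_\Z$, so $|\tr A|\le n^{O(1)}\log B$. The structure constants in this basis are $c_{ij}^le^\xi$. Since $\|[Y,Y']\|\le2\|Y\|\|Y'\|$, we get $\mathbb Ee^{2\xi}\le4k$. By Jensen's inequality, $\mathbb E\max(\xi,0)\le\frac12\log(1+4k)$. Therefore
\begin{equation}\label{eq:xi}
\mathbb E|\xi|=2\,\mathbb E\max(\xi,0)-\mathbb E\xi\le n^{O(1)}\log B .
\end{equation}

Now let $dA(Y,Y')=A[Y,Y']-[AY,Y']-[Y,AY']$, so that $|dA|^2=k\,\mathbb E\xi^2$. The unit vectors $y^i=-\theta y_i$ form the $\kappa$-dual basis. The tensor $\sum y^i\otimes y_i$ is invariant, and $\sum\ad y^i\ad y_i=1$. These two facts and the Jacobi identity give
\[
\sum_i[y^i,dA(y_i,Y)]=[Y,Z]-AY,\qquad\text{where }Z=\sum_i[y^i,Ay_i].
\]
Since $A\perp\ad Z$, it follows that $|A|\le|A+\ad Z|\le\sqrt k\,|dA|$. As $|\xi|\le3|A|$,
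\[
|A|^2\le k^2\,\mathbb E\xi^2\le3k^2|A|\,\mathbb E|\xi| .
\]
Together with (\ref{eq:xi}), this bounds $|A|$.
\end{proof}

Call $\theta\in X$ \emph{$\rho$-thick} if $|Y|_\theta\ge\rho$ for all nonzero $Y\in\fs_\Z$, and \emph{thick} if this holds with $1/\rho$ small. The point $\theta_v$ is thick, and $\Gamma$ preserves $\rho$-thickness.

\begin{lemma}\label{Lem:Diameter}
If $\theta,\theta'\in X$ are thick, then $\dist(\eta\theta,\theta')\le n^{O(1)}\log B$ for some $\eta\in\Gamma$.
\end{lemma}

\begin{proof}
We may assume that $X$ is not a point. The image of $\Gamma$ in the isometry group of $X$ is discrete, because $\Gamma$ preserves $\fs_\Z$. A Levi subalgebra of $\fh$ maps isomorphically onto $\fs$. It integrates to a $\Q$-homomorphism from a simply connected group $\mathbf S$ to the stabilizer of $v$, and some congruence subgroup $\Delta$ maps into $\Gamma$. Thus $\Gamma\backslash X$ has finite volume \cite{BH62} and satisfies the inequality of Lemma \ref{Lem:Gap}. Let $\mu$ be its normalized volume.

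\emph{Thick points have measure at least $1/2$.} Let $S$ be the product of the noncompact factors of the adjoint group of $\fs_\R$. Choose a unipotent one-parameter subgroup $u_t$ of $S$ that is nontrivial in every factor. By Moore's theorem \cite{Moo66}, it acts ergodically on the quotient of $S$ by the image of $\Delta$. Fix $\rho$. By Birkhoff's theorem, for almost every $g\in S$, the proportion of times at which $(u_tg)^{-1}\theta_v$ is $\rho$-thick tends to the measure of the $\rho$-thick part. Take such a $g$ close to the identity, and apply \textbf{Nondivergence} to the lattice $g\fs_\Z$ with the norm $|\cdot|_{\theta_v}$. We find that the $\rho$-thick part has measure at least $1/2$ for some $\rho$ with $1/\rho$ small.

\emph{Few balls cover the thick points.} Write a $\rho$-thick point as $h^{-1}\theta_v$ with $h\in H^1$. By Lemma \ref{Lem:Cartan}, $h$ satisfies the hypothesis of Lemma \ref{Lem:Reduce}, which gives a matrix $g$. Label the point by $(gv,\ g\bmod M)$. The number of labels is small. Suppose that $h^{-1}\theta_v$ and $h'^{-1}\theta_v$ have the same label. Then $\eta=g^{-1}g'$ lies in $\Gamma$, and
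\[
h\eta h'^{-1}=(hg^{-1})(h'g'^{-1})^{-1}
\]
is a bounded element of $H$. It therefore moves $\theta_v$ by at most $r=n^{O(1)}\log B$. So the two points are within distance $r$ in $\Gamma\backslash X$. By the previous step, the volume of $\Gamma\backslash X$ is at most a small multiple of the volume of an $r$-ball in $X$.

\emph{Balls around thick points are large.} The covolume of $\fs_\Z$ for $|\cdot|_\theta$ is $|\det\kappa|^{1/2}$, with the determinant taken in a basis of $\fs_\Z$. This is small. Since $\theta$ is thick, $\fs_\Z$ has a basis of small $\theta$-norm, and it has only a small number of vectors of small $\theta$-norm. Hence only a small number of automorphisms of $\fs_\Z$ move $\theta$ by at most $2r$. This number bounds the multiplicity of the projection to $\Gamma\backslash X$ on the $r$-ball around $\theta$. So the image $U$ of that ball has $1/\mu(U)$ small. The same holds for the image $U'$ of the $r$-ball around $\theta'$.

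\emph{Expansion.} We use the argument of Gromov and Milman \cite{GM83}. Put $d=2/\sqrt\lambda$, with $\lambda$ as in Lemma \ref{Lem:Gap}. Let $V$ be a set whose $d$-neighborhood $V_d$ has measure at most $1/2$. The function $f=\max(0,1-\dist(\cdot,V)/d)$ has variance at least $\mu(V)/2$, and $\int|\nabla f|^2\le\mu(V_d)/d^2$. Hence $\mu(V_d)\ge2\mu(V)$. After $n^{O(1)}\log B$ such steps, the neighborhoods of $U$ and $U'$ both have measure greater than $1/2$, so they meet.
\end{proof}

\subsection{The orbit problem}\label{Sec:Orbit}

Suppose now that $\gamma_0v=w$ for some $\gamma_0\in\GL_n(\Z)$. Normalize $w$ as we normalized $v$ in \S\ref{Sec:Stab}. Every $\gamma\in\gamma_0\Gamma$ then lies in $P$, and $\Ad\bar\gamma$ carries $\fs$ and $C$ to the corresponding algebras of $w$.

\begin{lemma}\label{Lem:Path}
There is $\gamma\in\gamma_0\Gamma$ with the following properties.
\begin{enumerate}
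\item[(a)] $\Ad\bar\gamma$ takes integer bases of $\fs$ and $C$ of small height to matrices of small height.
\item[(b)] $\gamma=\gamma't_l\cdots t_1$, where all factors lie in $\GL_n(\Z)$, the number $l$ is small, each $t_i$ is bounded, each $t_i\cdots t_1v$ has small height, and $\log\|\gamma'\|\le2^{n^{O(1)}}\log B$.
\end{enumerate}
In particular $\log\|\gamma\|$ is small.
\end{lemma}

\begin{proof}
Conjugation by $\bar\gamma$ preserves integrality and eigenvalues. By Lemma \ref{Lem:Center}, applied to $w$, the part of (a) concerning $C$ therefore holds for every $\gamma\in\gamma_0\Gamma$.

The pullback $\theta'$ of $\theta_w$ under $\Ad\bar\gamma_0$ is thick. By Lemma \ref{Lem:Diameter}, choose $\eta\in\Gamma$ with $\dist(\eta\theta_v,\theta')\le n^{O(1)}\log B$. Put $\gamma_1=\gamma_0\eta$ and $\phi=\Ad\bar\gamma_1$. Then $\phi$ has small operator norm from $|\cdot|_{\theta_v}$ to $|\cdot|_{\theta_w}$. By Lemma \ref{Lem:Cartan}, $\gamma_1$ satisfies (a).

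Let $R$ be the group of all $h\in H$ such that $\bar h$ commutes with $\fs$ and with each $\varepsilon_j$, and has determinant $1$ on each $\varepsilon_j\R^n$. The coset $\gamma_1R$ consists of the block triangular matrices $g$ satisfying three conditions:
\begin{itemize}
\item $gv=w$;
\item $\bar gY=\phi(Y)\bar g$ for $Y\in\fs$ and for $Y=\varepsilon_j$;
\item the map $\bar g:\varepsilon_j\R^n\to\phi(\varepsilon_j)\R^n$ has the same determinant as $\bar\gamma_1$.
\end{itemize}
In bases of the integer points of these subspaces, the last determinant is $\pm1$. To write $gv=w$ without inverses, let $g$ act on the dual factors of $w$. All the conditions are then equations of degree $O(n)$ with coefficients of small height. By the \textbf{Real bound}, $\gamma_1=g_*h$ with $h\in R^\circ$ and $\log\|g_*\|\le2^{n^{O(1)}}\log B$.

Choose $1=h_0,h_1,\dots,h_q=h$ in $R^\circ$ with every $h_{i+1}h_i^{-1}$ close to the identity. Each $h_i$ lies in $H^1$, and $\bar h_i$ centralizes $\fs$. So Lemma \ref{Lem:Reduce} gives matrices $g_i$ with $h_ig_i^{-1}$ bounded, uniformly in $i$, and we take $g_0=1$. The quotients $g_{i+1}g_i^{-1}$ are bounded. Label $g_i$ by
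\[
\bigl(g_iv,\ \ g_i\bmod M,\ \ \Ad\bar g_i|_\fs\bigr).
\]
On $\fs$ we have $\Ad\bar g_i=\Ad(\bar g_i\bar h_i^{-1})$, so the number of labels is small.

Suppose that $g_i$ and $g_j$ have the same label, with $i<j$. Then $g_j^{-1}g_i$ lies in $\Gamma$ and acts trivially on $\fs$. Multiply $g_j,g_{j+1},\dots$ on the right by this element, and delete $g_i,\dots,g_{j-1}$. The remaining terms keep their labels, and no new consecutive quotient appears. Repeat until all labels are distinct. The sequence now has small length, and it ends at $g_q\eta'$ for some $\eta'\in\Gamma$ acting trivially on $\fs$. Take its consecutive quotients as the $t_i$, and put $\gamma=\gamma_1\eta'$ and $\gamma'=\gamma_1g_q^{-1}=g_*(hg_q^{-1})$.
\end{proof}

\begin{lemma}\label{Lem:Rigid}
There is $\gamma\in\gamma_0\Gamma$ such that the entries of $\gamma$ and $\gamma^{-1}$ are among the coordinates of a regular zero of size $(n\log B)^{O(1)}$.
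\end{lemma}

\begin{proof}
Take $\gamma$ from Lemma \ref{Lem:Path} and put $\phi=\Ad\bar\gamma$.

\emph{The toral part.} The linear equations $aY=\phi(Y)a$, for $Y\in C$, have coefficients of small height and the invertible solution $a=\bar\gamma$. Take a basis of solutions of small height. The determinant has degree $n$, so some combination of this basis with coefficients in $\{0,\dots,n\}$ is invertible. Call it $a$. Then $a^{-1}\bar\gamma$ commutes with $C$. Let $\delta_j\in K_j^*$ be its determinant on the $K_j$-vector space $\varepsilon_j\Q^n$.

We claim that $\delta=\delta_j$ is computed by a circuit of size $(n\log B)^{O(1)}$. The construction is the compact representation of algebraic numbers; see \cite{Thi95}. Each conjugate $\sigma\delta$ is a product of at most $n$ eigenvalues of $a^{-1}\bar\gamma$. So $D\delta$ and $D\delta^{-1}$ are algebraic integers for a small integer $D$, and the norms of $\delta$ and $\delta^{-1}$ are small. Let $\tau_\sigma$ be $\log|\sigma\delta|$ minus its average over $\sigma$. Since $\log\|\gamma^{\pm1}\|$ is small, $|\tau_\sigma|\le2^q$ for an integer $q=n^{O(1)}\log B$.

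Put $\beta_0=\delta$ and $\beta_{q+1}=1$. For $1\le i\le q$, Minkowski's theorem gives a nonzero algebraic integer $\beta_i\in K_j$ with
\[
|\sigma\beta_i|\le|\mathrm{disc}\,K_j|^{1/2}\exp(2^{-i}\tau_\sigma)\quad\text{for all }\sigma .
\]
Its norm is a small nonzero integer. Hence, for all $0\le i\le q+1$, the number $\log|\sigma\beta_i|$ is within $n^{O(1)}\log B$ of $2^{-i}\tau_\sigma$. By Lemma \ref{Lem:Center}, each $\beta_i/\beta_{i+1}^2$ has small height. The recursion $\beta_i=(\beta_i/\beta_{i+1}^2)\,\beta_{i+1}^2$ proves the claim.

Choose a $K_j$-basis of $\varepsilon_j\Q^n$ among the columns of $\varepsilon_j$. For a matrix $A$, express the images of this basis under $\varepsilon_jA$ in the same basis, and let $\det_j(A)\in K_j$ be the determinant of the coefficients. In a $\Q$-basis of $K_j$ of small height, $\det_j$ is a polynomial map with a circuit of polynomial size. It is the $K_j$-determinant whenever $A$ commutes with $C$.

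\emph{The unipotent part.} Let $\fn$ be the Lie algebra of strictly block triangular matrices, and put $\fu=\fh\cap\fn$. Take a central series $(\fn_i)$ of $\fn$, spanned by matrix units, with one-dimensional factors. List the subalgebras $\fu+\fn_i$ and then the subalgebras $\fu\cap\fn_i$, omitting repetitions. This gives a chain
\[
\fn=\fm_1\supset\dots\supset\fm_{s+1}=\fu\supset\dots\supset0,
\]
in which each term is an ideal of codimension one in the preceding term. Choose integer matrices $Z_i\in\fm_i\setminus\fm_{i+1}$ of small norm that are divisible by $n!\,M$. Then $\exp Z_i\in\Gamma(M)$.

Any element of $\exp\fm_i$ can be multiplied on the right by integer powers of $\exp Z_i,\exp Z_{i+1},\dots$, in turn, until it has the form $\prod_{l\ge i}\exp(z_lZ_l)$ with $0\le z_l<1$. It is then bounded. We use this twice. First, the integer points of $\exp\fm_i$, modulo those of $\exp\fm_{i+1}$, form an infinite cyclic group. It has a generator in $\exp(zZ_i)\exp\fm_{i+1}$ with $0<z\le1$, and hence a bounded generator $b_i$. So we may write
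\[
\gamma=\bar\gamma\,b_1^{x_1}\cdots b_s^{x_s}u,\qquad x_i\in\Z,\quad u\in\exp\fu\cap\GL_n(\Z).
\]
Second, after multiplying $\gamma$ on the right by an element of $\Gamma\cap\exp\fu$, we may assume that $u$ is bounded. This does not change $\bar\gamma$.

\emph{The system.} The unknowns are a block diagonal matrix $\ell$, numbers $x_1,\dots,x_s$, and matrices $g,g'$. Put $b(x)=b_1^{x_1}\cdots b_s^{x_s}$, where $b_i^{x}=\sum_{l<n}\binom xl(b_i-1)^l$. The equations are
\begin{gather}
g=\ell\,b(x)\,u,\qquad gg'=1,\qquad gv=w,\label{E1}\\
\ell Y=\phi(Y)\ell\quad\text{for $Y$ in bases of $\fs$ and $C$},\label{E2}\\
{\det}_j(a^{-1}\ell)=\delta_j\quad\text{for all }j,\label{E3}
\end{gather}
where $g'$ stands for $g^{-1}$ in the expression $gv$. They have a circuit of size $(n\log B)^{O(1)}$, and $\gamma$ gives an integer solution.

Let $(\dot\ell,\dot x,\dot g,\dot g')$ lie in the kernel of the Jacobian at this solution, and put $Z=g^{-1}\dot g$. By (\ref{E1}), $Z\in\fh_\R$ and $\bar Z=\ell^{-1}\dot\ell$. By (\ref{E2}), $\bar Z$ commutes with $\fs$, so $\bar Z\in\fz_\R\subseteq C_\R$. The derivative of the left side of (\ref{E3}) is then $d_j\delta_j\varepsilon_j\bar Z$, where $d_j=\dim_{K_j}\varepsilon_j\Q^n$. Hence $\bar Z=0$. Thus $\dot\ell=0$ and $Z\in\fu_\R$, which gives $b^{-1}\dot b\in\fu_\R$. But
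\[
b^{-1}\dot b=\sum_{i=1}^s\dot x_i\Ad\bigl(b_{i+1}^{x_{i+1}}\cdots b_s^{x_s}\bigr)^{-1}\log b_i,
\]
and the vector multiplying $\dot x_i$ lies in $\fm_i\setminus\fm_{i+1}$. So $\dot x=0$, and then $\dot g=\dot g'=0$. The zero is regular.
\end{proof}

The normalizations of $v$ and $w$ were changes of basis by bounded integer matrices, and $\Gamma(M)$ is normal. So Lemmas \ref{Lem:Path}(b) and \ref{Lem:Rigid} hold for the original tensors as well.

\begin{theorem}\label{Thm:Orbit}
Fix a format. Given tensors $v,w$, a modulus $M$ and a matrix $\pi\in\GL_n(\Z/M)$, all in binary, consider the problem of deciding whether there is $\gamma\in\GL_n(\Z)$ with
\[
\gamma v=w\quad\text{and}\quad\gamma\equiv\pi\pmod M .
\]
With $n$ part of the input, this problem is in $\CH$. For fixed $n$, it can be decided in space $O(\log B)$, and a solution can be output in the same space.
\end{theorem}

\begin{proof}
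\emph{Algorithm.} In the general case, guess matrices $\gamma,\gamma^*$ of compressed integers of polynomial size. Accept if $\gamma\gamma^*=1$, $\gamma v=w$ and $\gamma\equiv\pi$. If a solution exists, Lemmas \ref{Lem:Rigid} and \ref{Lem:Hensel} provide a successful guess.

For fixed $n$, let $k$ be a sufficiently large constant. Form a graph whose vertices are the pairs $(v',\pi')$, where $v'$ is a tensor with $\|v'\|\le B^k$ and $\pi'\in\GL_n(\Z/M)$. Join $(v',\pi')$ to $(tv',t\pi')$ whenever both are vertices, $t\in\GL_n(\Z)$ and $\|t^{\pm1}\|\le B^k$. The product of the matrices $t$ along a walk from $(v,1)$ to $(w,\pi)$ is a solution. Conversely, if there is a solution then Lemma \ref{Lem:Path}(b) gives such a walk, because $\gamma'$ is bounded when $n$ is fixed. Apply \textbf{Connectivity}.

\emph{Complexity.} The guess is checked in $\CH$ by Lemma \ref{Lem:Residue}. The graph is undirected and has $B^{O(1)}$ vertices. Adjacency, and a matrix $t$ for each edge, are found in space $O(\log B)$. To output the product along the walk, compute it modulo primes with $O(\log B)$ bits and use Chinese remaindering.
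\end{proof}

\begin{corollary}
The following problems are in $\CH$, with the dimensions part of the input: isomorphism of rings with additive group $\Z^n$, conjugacy in $\GL_n(\Z)$, and isomorphism of three-dimensional integer arrays in the sense of \cite{GQSS26}.
\end{corollary}

\begin{proof}
Take $M=1$. For arrays, work on the direct sum of the three modules, and include the three projections in the tensor.
\end{proof}

\begin{remark}
Some compression is necessary, even when the stabilizer is trivial. Equip $\Z[\sqrt2]^{k+1}$ with multiplication by $\sqrt2$, the operator $\mathrm{diag}(0,1,\dots,k)$, and the product $(x,y)\mapsto(0,x_0y_0,\dots,x_{k-1}y_{k-1})$. Form $v$ by adding the vector $(1,0,\dots,0)$, and $w$ by adding $(1+\sqrt2,0,\dots,0)$. The only equivalence multiplies the $i$th coordinate by $(1+\sqrt2)^{2^i}$.
\end{remark}

\subsection{The word problem with compressed exponents}\label{Sec:Word}

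From now on $G$ is given by a consistent weighted nilpotent presentation. We let $B\ge2$ bound the absolute values of its exponents, and \emph{small} means at most $B^{(m+c)^{O(1)}}$. The \emph{bounded case} is the case in which $m$ and $c$ are fixed.

Say that a word in the letters $a_i^{\pm1}$ has \emph{scale} $S\ge1$ if, for every $k$, it has at most $S^k$ letters of weight $k$. The next proof labels the letters in P.~Hall's collection process, as is done in \cite{LS98}.

\begin{lemma}\label{Lem:Collect}
The normal form of a word of scale $S$ has scale at most a small multiple of $S$. If the word is given with nested binary exponents, its coordinates can be computed in polynomial time with a $\#\mathrm P$ oracle. In the bounded case, for words of length $B^{O(1)}$, space $O(\log B)$ suffices.
\end{lemma}

\begin{proof}
\emph{Algorithm.} First collect using (\ref{rel1}) only. For $i=1,\dots,m$, move the letters $a_i^{\pm1}$ to the left past all letters of larger index. Move them one at a time, leftmost first, and do not cancel.

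Label each original letter by its position. When $x$ moves past $y$, the subword $yx$ becomes $xyu$. Label the $s$th letter of $u$ by $(y,x,s)$, and call $y$ its \emph{parent} and $x$ its \emph{mover}. The label of a letter of weight $k$ is a tree whose leaves are original letters of total weight at most $k\le c$. So the number of such letters is at most a small multiple of $S^k$.

Labels that occur can be recognized efficiently. Let $\prec$ be the depth-first order on the forest defined by the parent relation, with a parent before its children. Here the roots are ordered by position. The children of one parent are ordered with later movers first, and then by $s$. The letters that have not yet moved always stand in the order $\prec$. Hence $x$ moves before $x'$ exactly when it has smaller index, or has the same index and $x\prec x'$. The label $(y,x,s)$ occurs if and only if:
\begin{itemize}
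\item $x$ and $y$ occur, $y\prec x$, and $x$ has smaller index than $y$;
\item $y$ is original, or its mover moves strictly before $x$;
\item $s$ is a position in the appropriate word $u$.
\end{itemize}
All these relations are computed by recursion over pairs of subtrees, in polynomial time. So each exponent in the collected word is a difference of two $\#\mathrm P$ functions.

Next take $i=1,\dots,m$ in turn. If $e_i<\infty$, replace the factor $a_i^t$ by $a_i^{t\bmod e_i}u_i^{\lfloor t/e_i\rfloor}$, and collect the letters of index greater than $i$ again.

\emph{Complexity.} The letters of $u_i$ have weight at least $\omega_i$. So each of the at most $m+1$ rounds multiplies the scale by the same small factor. In particular all labels have polynomial length. In the bounded case they have $O(\log B)$ bits and can be counted directly.
\end{proof}

Let $\fg$ be the rational Mal'cev Lie algebra of $G/T$, and let $\log:G\to\fg$ be the natural map \cite[Ch.~6]{Seg83}. Put $x_i=\log a_i$. The $x_i$ with $e_i=\infty$ form a basis of $\fg$, whose tails span a central series. Every Lie monomial in the $x_i$ of total weight greater than $c$ vanishes.

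We need two facts about the Baker--Campbell--Hausdorff formula in class $c$. First, put $f=(c!)^3$. The logarithm of any product of elements $\exp(\pm y_i)$ is a Lie polynomial in the $y_i$ with coefficients in $f^{-1}\Z$. To see this, expand the logarithm and apply Dynkin's projection. Second, $\log(\exp x\exp y)$ has a circuit of polynomial size in $x$, $y$ and the structure constants. Indeed, $z(t)=\log(\exp x\exp ty)$ is a polynomial of degree at most $c$, and its coefficients are found successively from
\[
z(0)=x,\qquad z'=\frac{\ad z}{1-e^{-\ad z}}\,y .
\]

\begin{lemma}\label{Lem:Lie}
In the basis above, the structure constants of $\fg$ and all the vectors $x_i$ have small height. They can be found in polynomial time with an oracle in $\CH$, and in space $O(\log B)$ in the bounded case.
\end{lemma}

\begin{proof}
Take logarithms in the relations. By (\ref{rel1}), $[x_j,x_i]$ is a combination of letters of weight at least $\omega_i+\omega_j$ and of longer monomials of weight greater than $\omega_i+\omega_j$. By (\ref{rel2}), if $e_i<\infty$ then $x_i$ is a combination of letters of larger index and of longer monomials of weight greater than $\omega_i$. These identities have a small number of terms, with small coefficients and a small common denominator.

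Rewrite a monomial by applying the first identity to an innermost bracket. If it is a single letter with $e_i<\infty$, apply the second. Each step raises the weight, or keeps the weight and shortens the monomial, or keeps the weight and raises the index of a single letter. After $O(c(c+m))$ steps only basis vectors remain. This proves the height bound.

To find the constants, search for a Lie algebra of small height with basis indexed by $\{i\mid e_i=\infty\}$, together with vectors for the other indices. Require that the bracket respect the filtration by weights, and that the exponentials of the $m$ vectors satisfy (\ref{rel1}) and (\ref{rel2}). Such an algebra receives a homomorphism from $\fg$ taking basis to basis, so it is $\fg$. The conditions are checked by Lemma \ref{Lem:Residue}, and in the bounded case by direct calculation.
\end{proof}

Put $N=E^{c^2}$. By \textbf{Roots}, every element of $G^N$ has the form $y^E$. If it has finite order, then $y\in T$ and $y^E=1$. Therefore
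\begin{equation}\label{eq:T}
G^N\cap T=1 .
\end{equation}

\begin{lemma}\label{Lem:Word}
Let $W$ be a product of powers of words $a_1^{t_1}\cdots a_m^{t_m}$, in which all exponents are compressed integers. Deciding whether $W=1$ in $G$ is in $\CH$. In the bounded case, suppose instead that $W$ has a bounded number of factors, with binary exponents of $B^{O(1)}$ bits. Then space $O(\log B)$ suffices.
\end{lemma}

\begin{proof}
\emph{Algorithm.} Find $\fg$ by Lemma \ref{Lem:Lie}. The vector $\log W$ is given by a circuit in the exponents. Reject unless it is zero, so that now $W\in T$.

Obtain $W'$ from $W$ by reducing all exponents modulo $N'=N^{c^2}$. Then $W'\equiv W$ modulo $G^{N'}$. If $W=1$, then $W'$ is an $N$th power by \textbf{Roots}. If $W'$ is an $N$th power, then $W\in G^N$, so $W=1$ by (\ref{eq:T}). It remains to search for $y$ with $y^N=W'$.

\emph{Complexity.} We bound the coordinates $s_i$ of such a $y$. Let $y_i=a_1^{s_1}\cdots a_i^{s_i}$. Since $a_{i+1}$ is central modulo $G_{i+2}$,
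\[
y_i^{-N}W'\equiv a_{i+1}^{Ns_{i+1}}\pmod{G_{i+2}} .
\]
If $e_{i+1}=\infty$, then $Ns_{i+1}$ is thus a coordinate of $y_i^{-N}W'$. Otherwise $s_{i+1}<B$. By Lemma \ref{Lem:Collect}, the scale of $y_{i+1}$ exceeds the larger of the scales of $y_i$ and $W'$ by at most a small factor, independent of $i$. So the coordinates of $y$ have polynomially many bits, and $O(\log B)$ bits in the bounded case. Guess or enumerate them, and check with Lemma \ref{Lem:Collect}. The test $\log W=0$ is in $\CH$ by Lemma \ref{Lem:Residue}. In the bounded case it consists of a bounded number of arithmetic operations.
\end{proof}

\subsection{Isomorphism}\label{Sec:Iso}

Let $\Lambda\subset\fg$ be the additive group generated by $\log G$, and let $\Lambda_0$ be the $\Z$-span of our basis. Let $D_0$ be a small common denominator of the constants in Lemma \ref{Lem:Lie}. Then
\[
\Lambda_0\subseteq\Lambda\subseteq f^{-1}D_0^{-2c}\Lambda_0 .
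\]
So $\Lambda$ is a lattice with a basis of small height, and $D_1[\Lambda,\Lambda]\subseteq\Lambda$ for a small positive integer $D_1$.

\begin{lemma}\label{Lem:Lift}
There is a small $M$ such that every automorphism $\alpha$ of $\fg$ that maps $\Lambda$ onto itself and acts trivially on $\Lambda/M\Lambda$ is induced by an automorphism of $G$.
\end{lemma}

\begin{proof}
Write $\bar G=G/T$ and $D=fD_0$. Since $[D\Lambda_0,D\Lambda_0]\subseteq fD\Lambda_0$, the set $\exp(D\Lambda_0)$ is a group. Removing leading coordinates one at a time shows that it is generated by the $\exp(Dx_i)$ with $e_i=\infty$. So it lies in $\bar G$, and $\exp(ND\Lambda_0)\subseteq\bar G^N$.

Let $x\in\log G$, and write $\alpha x=x+y$ with $y\in M\Lambda$. Then $\log(\exp(-x)\exp(x+y))$ is a Lie polynomial with coefficients in $f^{-1}\Z$, every monomial of which contains $y$. It therefore lies in $Mf^{-1}D_1^{-c}\Lambda$. For a suitable small $M$, this is contained in $ND\Lambda_0$. The same applies to $\alpha^{-1}$. So $\alpha$ defines an automorphism of $\bar G$ that is trivial modulo $\bar G^N$.

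By (\ref{eq:T}), $G$ is the fibre product of $\bar G$ and $G/G^N$ over $\bar G/\bar G^N$. The pair $(\alpha,\mathrm{id})$ is the required automorphism.
\end{proof}

Let $G^*$ be a second group, whose data we mark with a star, and take $B$, $m$, $c$ large enough for both presentations. We may assume that $\fg$ and $\fg^*$ have the same dimension $n$, and we use the same $D_1$ for both. In bases of $\Lambda$ and $\Lambda^*$ of small height, the brackets multiplied by $D_1$ are integer tensors $v$ and $w$ of small height. An isomorphism $G\to G^*$ induces a matrix $\gamma_0\in\GL_n(\Z)$ with $\gamma_0v=w$. Lemma \ref{Lem:Lift}, applied to $\gamma_0^{-1}\gamma$, gives the following.
\begin{equation}\label{eq:lift}
\parbox{0.85\textwidth}{Every $\gamma\in\GL_n(\Z)$ with $\gamma v=w$ and $\gamma\equiv\gamma_0\pmod M$ is induced by an isomorphism $\psi:G\to G^*$.}
\end{equation}

The coordinates $t_j$ of $\psi(a_i)$ with $e_j^*<\infty$ are less than $B$. Once they are known, a circuit of polynomial size recovers the others from $\gamma$. Start with $y=\gamma x_i$ and take $j=1,2,\dots$ in turn. If $e_j^*=\infty$, then $t_j$ is the coefficient of $x_j^*$ in $y$. In either case, replace $y$ by $\log(\exp(-t_jx_j^*)\exp y)$. The coordinates of $\psi^{-1}(a_i^*)$ are obtained from $\gamma^{-1}$ in the same way. We call this procedure \textbf{Recovery}.

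\begin{theorem}\label{Thm:CH}
The isomorphism problem for finitely generated nilpotent groups, given by consistent weighted nilpotent presentations with binary exponents, is in $\CH$. No bound on the class or the rank is needed. If the groups are isomorphic, there is an isomorphism $\psi$ such that the coordinates of all $\psi(a_i)$ and $\psi^{-1}(a_i^*)$ are compressed integers of polynomial size, and one can be found in polynomial space. For each fixed $c$, the problem is also in $\CH$ for arbitrary finite presentations of groups of class at most $c$.
\end{theorem}

\begin{proof}
Suppose that $G\cong G^*$. Apply Lemma \ref{Lem:Rigid} to $v$, $w$, $\gamma_0$ and the modulus $M$ of Lemma \ref{Lem:Lift}. The resulting $\gamma$ is induced by an isomorphism $\psi$, by (\ref{eq:lift}). Append the equations of \textbf{Recovery} to the system of Lemma \ref{Lem:Rigid}, treating the coordinates of finite relative order as constants. The coordinates of $\psi(a_i)$ and $\psi^{-1}(a_i^*)$ now belong to a regular zero of polynomial size. By Lemma \ref{Lem:Hensel} they are compressed integers of polynomial size.

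\emph{Algorithm.} Guess compressed coordinates for the images of the $a_i$ in $G^*$ and of the $a_i^*$ in $G$. Check that both assignments satisfy the defining relations, and that both composites fix the generators.

\emph{Complexity.} There are polynomially many checks, and each is an instance of Lemma \ref{Lem:Word}. So the problem is in $\mathrm{NP}$ relative to an oracle in $\CH$, and hence in $\CH$. All guesses can be tried in polynomial space. The last statement follows from Lemma \ref{Lem:Convert}.
\end{proof}

\begin{theorem}\label{Thm:Logspace}
For fixed $c$ and $r$, isomorphism of nilpotent groups of class at most $c$, given by arbitrary finite presentations on at most $r$ generators, is decidable in space $O(\log L)$, where $L$ is the length of the input. In particular it is decidable in polynomial time.
\end{theorem}

\begin{proof}
\emph{Algorithm.} Apply Lemma \ref{Lem:Convert}. We are now in the bounded case, with $B=L^{O(1)}$. Find $\fg$ and $\fg^*$ by Lemma \ref{Lem:Lie}, and reject if their dimensions differ. Run through all choices of:
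\begin{itemize}
\item bases of $\fg$ and $\fg^*$ of small height, and a small $D_1$ for which the scaled brackets are integer tensors $v,w$;
\item a small modulus $M$ and a matrix $\pi\in\GL_n(\Z/M)$;
\item the coordinates of finite relative order for the images of all generators, in both directions.
\end{itemize}
For each choice, use Theorem \ref{Thm:Orbit} to look for $\gamma$ with $\gamma v=w$ and $\gamma\equiv\pi$. If one is found, apply \textbf{Recovery}. Accept if the resulting coordinates are integers and pass the checks in the proof of Theorem \ref{Thm:CH}.

The algorithm accepts only after verifying an isomorphism. Conversely, suppose that $G\cong G^*$. Some choice uses bases of $\Lambda$ and $\Lambda^*$, the modulus of Lemma \ref{Lem:Lift}, and $\pi=\gamma_0\bmod M$. By (\ref{eq:lift}), whichever $\gamma$ is returned is induced by an isomorphism. So the algorithm accepts for the right choice of the remaining coordinates.

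\emph{Complexity.} A choice occupies $O(\log L)$ bits. The entries of $\gamma$ have $L^{O(1)}$ bits and are produced in logspace. Inverting $\gamma$ and applying \textbf{Recovery} take a bounded number of arithmetic operations. There are boundedly many checks, each in logspace by Lemma \ref{Lem:Word}. The test for one choice is therefore a composition of a bounded number of logspace functions.
\end{proof}

\end{document}
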